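\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ep}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Concentrated patches for exponentially long times]{Existence and regularity of concentrated patch solutions for exponentially long times for the Euler and generalized SQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By constructing an almost invariant manifold for the contour dynamics equation, together with an adiabatic invariant transversal to it, we desingularize general point vortex dynamics for the gSQG equation with $\alpha\in[0,2)$ over exponentially long times. Suitably prepared patches of radius $\ep$ stay regular, convex and nearly circular for a time $\exp(c\,\ep^{-2-\alpha})$, and their centers obey the point vortex equations up to $O(\ep^2)$, as long as the centers stay apart. If all strengths have the same sign, this holds for every initial configuration of distinct centers.
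\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{1-1}
\partial_t\theta+\mathbf v\cdot\nabla\theta=0,\qquad \mathbf v=\nabla^\perp\psi,\qquad \psi=K*\theta\qquad\text{in }\R^2,
\end{equation}
where $0\le\alpha<2$, $(x_1,x_2)^\perp=(x_2,-x_1)$, and $K(\bx)=K(|\bx|)$ is given by
\[
K(r)=\frac{r^{-\alpha}-1}{\alpha}\quad(0<\alpha<2),\qquad K(r)=-\log r\quad(\alpha=0).
\]
Up to an additive constant and a positive factor, $K$ is the fundamental solution of $(-\Delta)^{1-\alpha/2}$. Thus \eqref{1-1} is the Euler equation for $\alpha=0$ and the SQG equation for $\alpha=1$.

A \emph{patch solution} is a finite combination of characteristic functions of disjoint domains whose boundaries, parameterized counterclockwise by $\bx(x,t)$ with $x\in\T=\R/2\pi\mathbb Z$, satisfy the contour dynamics equation
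\begin{equation}\label{1-2}
\partial_t\bx\cdot(\partial_x\bx)^\perp=\partial_x\big[\psi(\bx(x,t),t)\big].
\end{equation}
For $\alpha>0$, regular patches exist locally in time \cite{Gan,CCCGW}. Near a single disc, Berti et al.\ \cite{BCGS} extended the lifespan to the inverse square of the size of the perturbation.

When the patches are small and far apart, with circulations $\pi\gamma_1,\dots,\pi\gamma_N$, their centers are expected to obey the point vortex system
\begin{equation}\label{1-3}
\dot X_i=F_i^0(X):=\pi\sum_{j\ne i}\gamma_j\nabla^\perp K(X_i-X_j).
\end{equation}
The basic question is which motions of \eqref{1-3} can be realized by true solutions of \eqref{1-1}, and for how long. It has been approached in two ways.

The first way gives global solutions for special motions. Hmidi and Mateu \cite{HM} desingularized co-rotating and travelling pairs for $\alpha\in[0,1)$, and Cao, Qin, Zhan and Zou \cite{CQZZ} treated co-rotating polygons and travelling pairs for $\alpha\in[1,2)$. Hassainia and Wheeler \cite{HW} considered general nondegenerate relative equilibria, and Garc\'ia and Haziot \cite{GH} continued the Euler pairs to global branches. Time-periodic Euler patches were obtained by KAM methods in \cite{HHM,FHM}. All these constructions need a motion which is rigid or periodic in a moving frame.

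The second way allows general motions, but for limited times. For the Euler equation with patches of size $\ep$, Marchioro and Pulvirenti \cite{MP} justified \eqref{1-3} on bounded time intervals, and D\'avila et al.\ \cite{DDMW} gave a precise description of such solutions. Butt\`a and Marchioro \cite{BM} reached times of order $|\log\ep|$, and Meyer \cite{Mey} showed that almost circular vortices stay concentrated on an algebraic time scale. For $\alpha>0$ we refer to \cite{GR,Ros,CGM}. Near an unstable configuration, a given trajectory of \eqref{1-3} can be lost after a logarithmic time \cite{Don}. On longer time scales one should therefore ask whether the patches survive and whether their centers keep obeying \eqref{1-3}.

We answer this question on an exponentially long time scale, for all $\alpha\in[0,2)$ and with no condition on the motion other than the absence of close encounters. To our knowledge, no time scale longer than a fixed power of $1/\ep$ was known for general motions, even for the Euler equation.

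We first fix some notation. Let $e(x)=(\cos x,\sin x)$. For a small function $f$ on $\T$ put
\[
R=\sqrt{1+2f},\qquad z(f)=R\,e,\qquad D(f)=\{re(x):0\le r<R(x)\}.
\]
Given $\gamma_1,\dots,\gamma_N\in\R\setminus\{0\}$, centers $X=(X_1,\dots,X_N)$ and shapes $f=(f_1,\dots,f_N)$, we set
\[
\theta[X,f]=\frac1{\ep^2}\sum_{i=1}^N\gamma_i\,\chi_{X_i+\ep D(f_i)},\qquad \mu=\ep^{2+\alpha}.
\]
The number $\mu$ is the turnover time of one patch. We write $H^n_\perp$ for the space of real $N$-tuples in $H^n(\T)$ whose Fourier coefficients of index $0$ and $\pm1$ vanish. The first condition fixes the area of each patch, and the second fixes the choice of its center. Finally,
\[
\Sigma_d=\{X\in\R^{2N}:|X_i-X_j|\ge d\text{ for all }i\ne j\}.
\]

\begin{theorem}\label{thm1}
Suppose $\alpha\in[0,2)$, $\gamma_1,\dots,\gamma_N\ne0$, $d>0$, and let $n\ge100$ be an integer. There are $c,C,\ep_0>0$ and, for each $\ep\in(0,\ep_0)$, real analytic maps $f_*:\Sigma_d\to H^n_\perp$ and $F:\Sigma_d\to\R^{2N}$ with
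\[
\|f_*(X)\|_{H^n}\le C\ep^{2+\alpha},\qquad |F(X)-F^0(X)|\le C\ep^2,
\]
such that the following holds. Let $X^0$ be an interior point of $\Sigma_d$, and let $f^0\in H^n_\perp$ satisfy
\begin{equation}\label{1-4}
\|f^0-f_*(X^0)\|_{H^n}\le\delta,\qquad\text{where}\quad \exp(-c\,\ep^{-2-\alpha})\le\delta\le\ep^C.
\end{equation}
Then \eqref{1-1} has a patch solution $\theta[X(t),f(t)]$ on an interval $[0,T]$, with data $(X^0,f^0)$ and with $f\in L^\infty(0,T;H^n_\perp)\cap C([0,T];H^{n-1}_\perp)$. It satisfies $X(t)\in\Sigma_d$ and
\begin{equation}\label{1-5}
\|f(t)-f_*(X(t))\|_{H^{n-1}}+|\dot X(t)-F(X(t))|\le\delta^c,\qquad 0\le t\le T.
\end{equation}
Either $T=\delta^{-c}$, or two of the centers $X_i(T)$ are at distance $d$.
\end{theorem}

For vortices of one sign the second alternative does not occur. Let
\[
H(X)=\sum_{i<j}\gamma_i\gamma_jK(X_i-X_j),\qquad \mathcal I(X)=\sum_i|\gamma_i||X_i|^2 .
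\]

\begin{theorem}\label{thm2}
Suppose $\alpha\in[0,2)$, all $\gamma_i$ have the same sign, and $X^0_1,\dots,X^0_N$ are distinct. If $d$ and then $\ep$ are small enough, the solution of Theorem \ref{thm1} exists up to $T=\delta^{-c}$. In particular, the smallest $\delta$ in \eqref{1-4} gives
\[
T=\exp\big(c^2\ep^{-2-\alpha}\big).
\]
Throughout $[0,T]$ the patches are disjoint and strictly convex, and
\[
\dot X=F^0(X)+O(\ep^2),\qquad H(X)=H(X^0)+O(\ep^2),\qquad \mathcal I(X)=\mathcal I(X^0)+O(\ep^2).
\]
\end{theorem}

\begin{remark}
The motion of the centers may be unstable or chaotic. There is no nonresonance condition on the strengths, and no small value of $\ep$ is excluded. Taking for $\delta$ a large power of $\ep$, we obtain any prescribed algebraic lifespan for a ball of data of algebraic radius.
\end{remark}

\begin{remark}
The solutions are not shown to be global, and the data must be prepared as in \eqref{1-4}. Exact discs, for example, are in general not covered. This differs from \cite{MP,BM}, where the shape of the data is arbitrary.
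\end{remark}

The proof has three steps. We first construct the manifold $f=f_*(X)$, which is invariant up to an exponentially small error. Near it, a Gronwall argument loses a fixed negative power of $\ep$ in the exponent at best, so we need quantities that are almost conserved. In a weak norm we use the total action of the Kelvin waves. It is coercive because the disc maximizes the energy, and its construction uses only the gap between positive and negative frequencies. In a high norm we use a weighted energy built on the adiabatic invariant of the rays of the linearized equation. This energy grows at most linearly in time, and interpolation between the two norms closes the argument.

The exponential estimates come from the optimal truncation method of Neishtadt \cite{Nei}; see \cite{GL,KW} for its use on slow manifolds. The second step is a version of Nenciu's exponential adiabatic theorem \cite{Nen}. The idea of gaining derivatives in a high order energy to obtain polynomial growth is familiar from linear Schr\"odinger equations, see \cite{BGMR}.

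This paper is organized as follows. Section 2 constructs the almost invariant manifold, and Section 3 proves its stability in a weak norm. In Section 4 we estimate the high derivatives of the boundary and prove both theorems. Three auxiliary lemmas are collected in the appendix.

\section{Existence of an almost invariant manifold}

We write $\partial=\partial_x$ and $\jb j=(1+j^2)^{1/2}$. Implicit constants depend only on $\alpha,N,\gamma_i,d,n$, and $\ep$ is always small. Let
\[
\ell(j)=1\ \ (\alpha<1),\qquad \ell(j)=1+\log\jb j\ \ (\alpha=1),\qquad \ell(j)=\jb j^{\alpha-1}\ \ (\alpha>1).
\]
The complex Banach spaces $\W^s$ and $\W^s_\ell$ are defined by the norms $\sum\jb j^s|\hat h_j|$ and $\sum\jb j^s\ell(j)|\hat h_j|$. We denote by $\Pi_1$ the projection on the modes $\pm1$. Put $\Sigma=\Sigma_{d/2}$, and let $\Sigma(r)$ be its $r$-neighborhood in $\C^{2N}$. The small constants $r$ and $c_0$ below will be decreased finitely many times.

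\subsection{The contour dynamics equation}
For $\bx=X_i+\ep z(f_i)$, the left side of \eqref{1-2} equals $\ep^2\partial_tf_i+\ep\partial(\dot X_i\cdot z(f_i)^\perp)$. We separate the self-induced part of $\psi$ from the rest by setting
\[
P(f)(x)=\int_{D(f)}K(z(f)(x)-\by)\,d\by,\qquad \psi_i(\bx)=\sum_{j\ne i}\gamma_j\int_{D(f_j)}K(\bx-X_j-\ep\by)\,d\by,
\]
\[
\Xi_i(\by)=\ep^{-2}\big[\psi_i(X_i+\ep\by)-\psi_i(X_i)-\ep F_i^0(X)\cdot\by^\perp\big],\qquad S_i(X,f)=\Xi_i(z(f_i)).
\]
We shall often use the identity
\begin{equation}\label{2-1}
K(rr')=r^{-\alpha}K(r')+K(r).
\end{equation}
With the fast time $\tau=t/\mu$ and $u=\ep^{1+\alpha}(\dot X-F^0(X))$, equation \eqref{1-2} becomes
\begin{equation}\label{2-2}
\begin{gathered}
X_\tau=\mu F^0(X)+\ep u,\qquad f_\tau=\partial B(X,f,u),\\
B_i=\gamma_iP(f_i)+\mu S_i(X,f)-u_i\cdot z(f_i)^\perp .
\end{gathered}
\end{equation}
Here $u(\tau)$ is free, since it only describes the choice of the centers.

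For small $f$ with zero mean, each $D(f_j)$ has area $\pi$. Taylor's formula then shows that $\Xi_i$ is holomorphic in $(\by,X,f)$, and bounded uniformly in $\ep$, for bounded $\by\in\C^2$ and $X\in\Sigma(r)$. Hence $S$ is holomorphic and bounded from $\Sigma(r)$ times a small ball of $\W^s$ into $\W^s$. For $f=0$, $\Xi_i$ is a quadratic form plus $O(\ep)$, so that
\begin{equation}\label{2-3}
\Pi_1S(X,0)=O(\ep).
\end{equation}

\begin{lemma}\label{lem2-1}
There is $r_0>0$ such that, for every $s\ge1$, $P$ is holomorphic from $\{f\in\W^s_\ell:\|f\|_{\W^1}<r_0\}$ to $\W^s$, and $\|P(f)-P(0)\|_{\W^s}\le C_s\|f\|_{\W^s_\ell}$. If $f$ is small in $\W^5_\ell$, the Fourier matrix of $M(f)=\partial(dP(f)-dP(0))$ satisfies
\begin{equation}\label{2-4}
|M(f)_{kj}|\lesssim\|f\|_{\W^5_\ell}\,\jb{k-j}^{-4}\jb j\ell(j).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=2|\sin(y/2)|$ and $\delta_yf=f(\cdot+y)-f$. Rescale $D(f)$ by $R(x)$, and use polar coordinates with radius $r=\sqrt{1+2\sigma t}$. By \eqref{2-1},
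\begin{equation}\label{2-5}
P(f)=|D(f)|K(R)+R^{2-\alpha}\Big[P(0)+\int_\T\sigma\int_0^{\delta_yf/(\sigma R^2)}K(\sigma\Theta)\,dt\,dy\Big],
\end{equation}
where $\Theta^2=r+4t^2/(1+r)^2$. The function $\Theta$ is holomorphic and close to $1$ for small $t$, uniformly in $\sigma\in[0,2]$. So the $y$-integrand is a power series without constant term in $\delta_yf/(\sigma R^2)$, and its $m$-th coefficient is at most $C^m\sigma(\sigma^{-\alpha}+|K(\sigma)|)$. We also have
\[
|e^{\ii ky}-1|\le|k|\sigma,\qquad \int_\T(\sigma^{-\alpha}+|K(\sigma)|)\,|e^{\ii ky}-1|\,dy\lesssim\ell(k).
\]
Expand \eqref{2-5} in powers of $f$. Apply the second bound to the factor $\delta_yf$ of highest frequency, and the first bound to the other such factors. The term of degree $m$ is then a multilinear Fourier multiplier which, for $|k_1|=\max|k_i|$, is bounded by $C^m\ell(k_1)\jb{k_2}\cdots\jb{k_m}$. Its norm in $\W^s$ is therefore at most $C^mm^{s+1}\|f\|_{\W^s_\ell}\|f\|_{\W^1}^{m-1}$, and the corresponding multilinear bound holds too. This proves the first claim.

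Since $P$ commutes with translations, $M(f(\cdot+t))_{kj}=e^{\ii(k-j)t}M(f)_{kj}$. As an operator from $\W^1_\ell$ to $\W^0$, $M(f(\cdot+t))$ and its first four derivatives in $t$ are $O(\|f\|_{\W^5_\ell})$. Applying them to $e^{\ii jx}$ gives \eqref{2-4}.
\end{proof}

\begin{lemma}\label{lem2-2}
For small real $f\in\W^5_\ell$, $z=z(f)$ and smooth $h$,
\begin{equation}\label{2-24}
-dP(f)h(x)=\int_\T K(z(x)-z(y))\big(h(x)-h(y)\big)\,dy-h(x)\,(dP(f)1)(x).
\end{equation}
In particular $dP(f)$ is symmetric. With $\lambda_j$ as in Lemma \ref{A-1}, $-dP(0)e^{\ii jx}=(\lambda_j-\lambda_1)e^{\ii jx}$ for $j\ne0$.
\end{lemma}

\begin{proof}
For $\alpha<1$, $dP(f)h$ is the sum of $\int K(z(x)-z(y))h(y)\,dy$, which comes from the variation of the domain, and of a function times $h(x)$, which comes from the variation of the point $z(x)$. Subtracting $h\,dP(f)1$ gives \eqref{2-24}. By \eqref{2-5} both sides are analytic in $\alpha\in(0,2)$, so the formula holds for all $\alpha$. At $f=0$ it shows that $-dP(0)$ has symbol $\lambda_j$ plus a constant. The constant is $-\lambda_1$, because translating a disc does not change the value of $P$.
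\end{proof}

Thus the linearization of \eqref{2-2} at $f=0$, $u=0$, $\mu=0$ is the operator $L_0$ which acts on the $i$-th component by
\begin{equation}\label{2-6}
L_0e^{\ii jx}=-\ii\gamma_i\omega_je^{\ii jx},\qquad \omega_j=j(\lambda_j-\lambda_1).
\end{equation}
By Lemma \ref{A-1}, $\omega_{\pm1}=0$, and $\omega_j/j$ is positive and comparable to $\ell(j)$ for $|j|\ge2$.

\subsection{Construction of the manifold}

\begin{lemma}\label{lem2-3}
There are holomorphic maps $f_*:\Sigma(r)\to(\W^{n+3}_\ell)^N$ and $u_*:\Sigma(r)\to\C^{2N}$, real on $\Sigma$, such that $f_*$ has no modes $0,\pm1$, $\|f_*\|_{\W^{n+3}_\ell}\lesssim\mu$ and $|u_*|\lesssim\mu\ep$. Moreover, with $F=F^0+\ep u_*/\mu$ and $\D=F\cdot\nabla_X$,
\begin{equation}\label{2-7}
\mathrm{Res}:=\mu\D f_*-\partial B(X,f_*,u_*)\quad\text{satisfies}\quad\|\mathrm{Res}\|_{\W^{n+2}}\lesssim e^{-c_0/\mu}.
\end{equation}
\end{lemma}

\begin{proof}
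Let $\mathcal X$ consist of the pairs $w=(h,U)$ with $U\in\C^{2N}$ and $h\in(\W^{n+3}_\ell)^N$ free of the modes $0,\pm1$. Let $\mathcal Y$ consist of the elements of $(\W^{n+2})^N$ with zero mean. By \eqref{2-6}, $\mathcal Lw=L_0h-\partial(U\cdot e^\perp)$ is an isomorphism from $\mathcal X$ to $\mathcal Y$. For $(f_*,u_*)=\mu w$, the equation $\mathrm{Res}=0$ reads
\[
\mathcal Lw=-\partial S(X,0)+\mu\mathcal N(X,w)+\mu(F^0+\ep U)\cdot\nabla_Xh .
\]
By Lemma \ref{lem2-1}, $\mathcal N$ is holomorphic and bounded on each ball of $\mathcal X$ for small $\ep$. Lemma \ref{A-2} now gives \eqref{2-7} with $w=O(1)$, and its iteration preserves reality. Applying $\Pi_1$ to the equation and using \eqref{2-3}, we get $U=O(\ep)$.
\end{proof}

On $N$-tuples with zero mean, define
\[
L(X)=\partial\,d_fB(X,f_*,u_*),\qquad \Omega(h,\tilde h)=\sum_i\gamma_i\int_\T h_i\,\partial^{-1}\tilde h_i\,dx .
\]
The form $\Omega$ is antisymmetric. A displacement $\ep Y$ of the centers along the manifold moves the boundaries by
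\[
V(X)Y=\ep\,Y\cdot\nabla_Xf_*+\big(\partial(Y_i\cdot z(f_{*i})^\perp)\big)_{i=1}^N .
\]
The map $V$ differs by $O(\mu)$ from an isomorphism of $\R^{2N}$ onto the modes $\pm1$.

\begin{lemma}\label{lem2-4}
\textup{(i)} $L=L_0+\mu L_1$, with $L_1$ holomorphic on $\Sigma(r)$. The Fourier matrices of the diagonal blocks of $L_1$ are $O(\jb{k-j}^{-4}\jb j\ell(j))$. Those of the blocks which couple different patches are $O(\jb k^{-4}\jb j^{-4})$.

\textup{(ii)} For $X\in\Sigma$, $\Omega(Lh,\tilde h)+\Omega(h,L\tilde h)=0$.

\textup{(iii)} For $X\in\Sigma$, $\mu\D V+\mu V\nabla F=LV+O(e^{-c_0/\mu})$ as maps from $\R^{2N}$ to $L^2$.
\end{lemma}

\begin{proof}
Write $\bx_i=X_i+\ep z(f_{*i})$. Modulo functions independent of $x$,
\[
(d_fB\,h)_i=\gamma_idP(f_{*i})h_i+m_ih_i+\ep^\alpha\sum_{j\ne i}\gamma_j\int_\T K(\bx_i(x)-\bx_j(y))h_j(y)\,dy,
\]
where
\begin{equation}\label{2-8}
m_i=R_i^{-1}\big(\mu\nabla\Xi_i(z_i)\cdot e-u_i\cdot e^\perp\big).
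\end{equation}
The function $m_i$ is $O(\mu)$ in $\W^n$. The mixed derivative $\partial_x\partial_y$ of the last kernel carries a factor $\ep^2$, and $h_j$ has zero mean. Together with \eqref{2-4}, this proves (i). By Lemma \ref{lem2-2}, the form $\Omega(\tilde h,Lh)=\sum_i\gamma_i\int\tilde h_i(d_fB\,h)_i$ is symmetric, which is (ii).

For (iii), let $X(\tau;s)$ solve $X_\tau=\mu F(X)$ with $X(0;s)=X+s\ep Y$. Consider the curves $X_i(\tau;s)+\ep z(f_{*i}(X(\tau;s)))$. They satisfy \eqref{1-2} up to the error $\ep^{-\alpha}\mathrm{Res}$. Multiplied by $dx$, this identity does not depend on the parameterization. Describe the same curves as radial graphs $g(\tau;s)$ about the centers $X(\tau;0)$. Then $g$ satisfies the second equation of \eqref{2-2}, with $X=X(\tau;0)$ and $u=u_*(X(\tau;0))$, up to an error obtained from $\mathrm{Res}\,dx$ by a change of angle. At $s=0$ this change is the identity and its $s$-derivative is $O(|Y|)$. So by \eqref{2-7} and Cauchy's estimate, the $s$-derivative of the error is $O(e^{-c_0/\mu}|Y|)$.

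Computing $\partial_s\bx\cdot(\partial\bx)^\perp$ in both descriptions gives $\partial_sg|_{s=0}=VY(\tau)$, where $\ep Y(\tau)=\partial_sX(\tau;0)$ and so $Y_\tau=\mu\nabla F\,Y$. Differentiating the equation for $g$ at $s=0$, $\tau=0$ yields (iii).
\end{proof}

\section{Stability of the manifold in a weak norm}

Let $\Lambda$ be the Fourier multiplier with symbol $|j|\ell(j)$. Let $H_+\subset(L^2)^N$ be the closed span of the modes $e^{\ii jx}$, placed in the $i$-th component, with $|j|\ge2$ and $\gamma_ij>0$. Let $H_r$ be the closed span of all the remaining modes with $j\ne0$. Superscripts such as $L^{r+}$ denote the corresponding blocks. We first deform $H_+$ into an almost invariant bundle.

\begin{lemma}\label{lem3-1}
There is a holomorphic family $Z(X):H_+\to H_r$ on $\Sigma(r)$ such that $\Lambda Z$ and $Z\Lambda$ have Hilbert--Schmidt norm $O(\mu)$, and such that $Ev=v+Zv$ and $M=L^{++}+L^{+r}Z$ satisfy
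\begin{equation}\label{3-1}
\|(\mu\D E-LE+EM)v\|_{L^2}\lesssim e^{-c_0/\mu}\|v\|_{L^2}\qquad(v\in H_+,\ \Lambda v\in L^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the space of Hilbert--Schmidt operators from $H_+$ to $H_r$, and let $\mathcal X=\{w:\Lambda w,\,w\Lambda\in\mathcal Y\}$. The map $\mathcal Lw=L_0w-wL_0$ multiplies the entry of $w$ from the mode $(i,j)$ to the mode $(i',k)$ by $\ii(\gamma_i\omega_j-\gamma_{i'}\omega_k)$. Since $\gamma_i\omega_j>0\ge\gamma_{i'}\omega_k$, the size of this factor is comparable to $|j|\ell(j)+|k|\ell(k)$. Hence $\mathcal L:\mathcal X\to\mathcal Y$ is an isomorphism.

By Lemma \ref{lem2-4}(i) and Schur's test, $L_1\Lambda^{-1}$ and $\Lambda^{-1}L_1$ are bounded on $L^2$. If a mode of $H_+$ and a mode of $H_r$ belong to the same patch, then $\jb{k-j}\gtrsim|k|+|j|$. So $L_1^{r+}$ and $L_1^{+r}$ are Hilbert--Schmidt, with bounded norms.

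The $H_+$-component of the expression in \eqref{3-1} is zero. For $Z=\mu w$, its $H_r$-component vanishes if
\[
\mathcal Lw=-L_1^{r+}-\mu\big(L_1^{rr}w-wL_1^{++}-\mu wL_1^{+r}w\big)+\mu\D w .
\]
Lemma \ref{A-2} applies to this equation and gives the result.
\end{proof}

The solutions will be obtained as limits of solutions of the regularized system
\begin{equation}\label{3-2}
X_\tau=\mu F^0(X)+\ep u,\qquad f_\tau=\partial B(X,f,u)+\nu\partial^2f,\qquad \Pi_1\partial B(X,f,u)=0 .
\end{equation}
For small $f$ the last equation determines $u$ as an analytic function of $(X,f)$, and the modes $0,\pm1$ of $f$ remain zero. By Lemma \ref{lem2-1}, the nonlinear term loses less than two derivatives. Its bound is linear in the highest norm; for $S$ and $z$ this follows from the same power series argument. So \eqref{3-2} is a semilinear parabolic system. For $\nu>0$ and smooth data it has a smooth solution, which continues as long as $X\in\Sigma$ and $f$ is small in $\W^5_\ell$.

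Put $\rho=f-f_*(X)$ and $\zeta=u-u_*(X)$, so that $X_\tau=\mu F+\ep\zeta$. Let $\kappa=\min\{\frac12,1-\alpha\}$ if $\alpha<1$, and $\kappa=\min\{\frac12,2-\alpha\}$ if $\alpha\ge1$. Until the proof of Theorem \ref{thm1}, we consider a smooth solution of \eqref{3-2} on an interval $[0,\tau_*]$ on which
\begin{equation}\label{3-3}
X\in\Sigma,\qquad\|\rho\|_{H^{n-\kappa}}\le\eta,\qquad\text{where}\quad \max\{\nu,e^{-c_0/\mu}\}\le\delta\le\eta\le\mu .
\end{equation}

\begin{lemma}\label{lem3-2}
We have $|\zeta|\lesssim\|\rho\|_{H^3}+\delta$, $\|\rho_\tau\|_{\W^{45}}\lesssim\eta$, and
\[
\|\rho(\tau)\|_{H^{-1/2}}\lesssim\|\rho(0)\|_{H^{-1/2}}+\int_0^\tau\big(\|\rho\|_{H^3}^2+\delta\big)\,d\tau' .
\]
\end{lemma}

\begin{proof}
Subtracting \eqref{2-7} from \eqref{3-2} gives
\begin{equation}\label{3-4}
\rho_\tau=L\rho-V\zeta+\mathcal R,\qquad\|\mathcal R\|_{L^2}\lesssim\|\rho\|_{H^3}^2+|\zeta|\|\rho\|_{H^3}+\delta .
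\end{equation}
Since $\Pi_1\rho=0$ and $\Pi_1V$ is invertible, the bound on $\zeta$ follows. The bound on $\rho_\tau$ follows from the same subtraction, made in $\W^{45}$. In the rest of the proof, $\mathcal O$ denotes any term of size $O(\|\rho\|_{H^3}^2+\delta)$ in $L^2$. In particular $\mathcal R=\mathcal O$.

The real linear map $(v,Y)\mapsto Ev+\overline{Ev}+VY$ sends $H_+\times\R^{2N}$ to the real $N$-tuples with zero mean. It differs by $O(\mu)$ from a fixed isomorphism, both in $L^2$ and in $H^{-1/2}$. So we may write
\begin{equation}\label{3-5}
\rho=Ev+\overline{Ev}+VY .
\end{equation}
From $\Pi_1\rho=0$ we get $|Y|\lesssim\mu\|v\|_{H^{-1/2}}$. Hence $\|\rho\|_{H^{-1/2}}$ is comparable to $\|v\|_{H^{-1/2}}$. Projecting \eqref{3-5} on $H_+$ also shows that $\Lambda v\in L^2$.

Differentiate \eqref{3-5} in $\tau$. Since $X_\tau=\mu F+\ep\zeta$, \eqref{3-1} and Lemma \ref{lem2-4}(iii) give
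\begin{equation}\label{3-6}
(Ev)_\tau=LEv+E(v_\tau-Mv)+\mathcal O,\qquad (VY)_\tau=LVY+V(Y_\tau-\mu\nabla F\,Y)+\mathcal O .
\end{equation}
Comparing with \eqref{3-4}, we find
\[
E(v_\tau-Mv)+\overline{E(v_\tau-Mv)}+V(Y_\tau-\mu\nabla F\,Y+\zeta)=\mathcal O .
\]
Thus $v_\tau-Mv=\mathcal O$, and by \eqref{3-6} the function $h=Ev$ solves $h_\tau=Lh+\mathcal O$.

Now define the total action
\[
\mathcal A=\frac1{2\pi\ii}\,\Omega(h,\bar h)=\sum_{i}\sum_{j\ne0}\frac{\gamma_i}{j}\,|\hat h_{i,j}|^2 .
\]
The weights $\gamma_i/j$ are positive on $H_+$, and $\|Zv\|_{L^2}\lesssim\mu\|v\|_{H^{-1/2}}$. So $\mathcal A$ is comparable to $\|v\|_{H^{-1/2}}^2$. Since $L$ is real, Lemma \ref{lem2-4}(ii) shows that it does not contribute to $\mathcal A_\tau$. Therefore $|\mathcal A_\tau|\lesssim\mathcal A^{1/2}(\|\rho\|_{H^3}^2+\delta)$, which proves the last claim.
\end{proof}

\section{Regularity and convexity}

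In this section we show that, under \eqref{3-3}, the norm $\|f\|_{H^n}$ grows at most linearly for times up to $1/\eta$. We fix one patch and drop its index. Note that $\|f\|_{H^{n-\kappa}}\lesssim\mu$ and $|u|\lesssim\mu$. The symbol classes $S^r$ and the operators $\Op(b)$ are those of Lemma \ref{A-3}, and $\beta_0,\beta_1,\lambda(\xi)$ are those of Lemma \ref{A-1}. We put $D=-\ii\partial$. An operator is called \emph{negligible} if it is bounded from $H^{-\kappa}$ to $L^2$, uniformly in $\ep$.

\begin{lemma}\label{lem4-1}
Let $g=\partial^nf$ and $a=|\partial z|^{-\alpha}$. There is a real function $m$ such that, with
\[
q(x,\xi)=\gamma\big(a\lambda(\xi)+m\big),\quad A_0=\gamma\big(\tfrac12(a\lambda(D)+\lambda(D)a)+m\big),\quad \mathsf P=\tfrac12(DA_0+A_0D),
\]
we have
\begin{equation}\label{4-1}
g_\tau=-\ii\mathsf Pg-(n+\tfrac12)\Op(q_x)g+\nu\partial^2g+O_{L^2}(1).
\end{equation}
The functions $a,m\in\W^{25}$ depend holomorphically on $X\in\Sigma(r)$, on small $u$, and on small shapes in $\W^{40}_\ell$. They equal $1+O(\mu)$ and $m^0+O(\mu)$, where $m^0=\beta_0-\lambda_1$.
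\end{lemma}

\begin{proof}
Differentiating $P(f(\cdot+t))=P(f)(\cdot+t)$ in $t$ gives $d^2P(f)[\partial f,\cdot\,]=[\partial,dP(f)]$ and
\[
\partial^nP(f)=dP(f)g+n[\partial,dP(f)]\partial^{-1}g+\sum C_{n_1\dots n_k}\,d^kP(f)[\partial^{n_1}f,\dots,\partial^{n_k}f].
\]
In the sum, $n_1\le n-2$ and $n_2,\dots,n_k\le n/2$. By \eqref{2-4}, $f\mapsto\partial\,dP(f)\Lambda^{-1}$ is a bounded holomorphic map from a ball of $\W^5_\ell$ to the bounded operators on $L^2$. By Cauchy's estimate, the derivative $\partial$ of each term of the sum is bounded in $L^2$ by
\[
C\|\Lambda\partial^{n_1}f\|_{L^2}\prod_{l\ge2}\|\partial^{n_l}f\|_{\W^5_\ell}\lesssim1 .
\]
The remaining part of $B$ is a smooth function of $x$ and $f(x)$. Its derivative with respect to $f(x)$ is the function in \eqref{2-8}, now evaluated on the solution; call it $\tilde m$. The chain rule then shows that, with $A=-\gamma\,dP(f)-\tilde m$,
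\begin{equation}\label{4-2}
g_\tau=-\partial Ag-n\,\partial[\partial,A]\partial^{-1}g+\nu\partial^2g+O_{L^2}(1).
\end{equation}

Next we expand $A$. Write $|z(x)-z(y)|=\sigma Q(x,y)$ with $\sigma=2|\sin\frac{x-y}2|$. The function $Q$ is regular, symmetric, and equal to $|\partial z|$ on the diagonal. Hence $Q^{-\alpha}=\frac12(a(x)+a(y))+\sigma^2\tilde Q$ with $\tilde Q$ regular, and by \eqref{2-1}
\[
K(z(x)-z(y))=\tfrac12(a(x)+a(y))K(\sigma)+\tilde K,\qquad\tilde K=\sigma^2K(\sigma)\tilde Q+K(Q).
\]
Let $\Lambda_0$ be the multiplier with symbol $\lambda_j$. Formula \eqref{2-24} becomes
\[
Ah=\frac\gamma2(a\Lambda_0+\Lambda_0a)h+\Big(A1-\frac\gamma2\Lambda_0a+\gamma\int\tilde K\,dy\Big)h-\gamma\int\tilde Kh(y)\,dy .
\]
We define $m=\beta_0a+\gamma^{-1}A1-\frac12\Lambda_0a+\int\tilde K\,dy$. This formula gives the holomorphic dependence, and the value $m^0$ at the disc follows from Lemma \ref{lem2-2}.

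The Fourier coefficients of $\sigma^2K(\sigma)$ are second differences of $\lambda_j$, so they are $O(\jb j^{\alpha-3})$ by Lemma \ref{A-1}. Consequently the matrix of $A-A_0$ is $O(\jb{k-j}^{-10}\jb j^{\alpha-3})$, and replacing $A$ by $A_0$ in \eqref{4-2} produces negligible operators. Finally, $\partial A_0=\ii\mathsf P+\frac12[\partial,A_0]$, and both $[\partial,A_0]$ and $\partial[\partial,A_0]\partial^{-1}$ differ from $\Op(q_x)$ by negligible operators. Since $\|g\|_{H^{-\kappa}}\lesssim1$, we obtain \eqref{4-1}.
\end{proof}

The rays of \eqref{4-1} are the trajectories of the Hamiltonian $p=\xi q$. The next lemma provides a family of curves $\xi=I\varphi(x,I,\tau)$ which is almost transported by these rays.

\begin{lemma}\label{lem4-2}
For $I$ larger than a fixed constant there is a real function $\varphi(x,I,\tau)$ such that, as symbols in $(x,I)$, $\varphi-1=O(\mu)$ and $\varphi_\tau=O(1)$ in $S^0$, and
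\begin{equation}\label{4-8}
\varphi_\tau+\partial\big[\varphi\,q(x,I\varphi)\big]=r_1+r_2,\qquad r_1=O(\eta)\text{ in }S^0,\quad r_2=O(1)\text{ in }S^{-\kappa}.
\end{equation}
\end{lemma}

We prove it in two cases. A subscript $*$ means that a quantity is evaluated at $(X,f_*(X),u_*(X))$. By Lemma \ref{lem3-2},
\begin{equation}\label{4-3}
\|a-a_*\|_{\W^{25}}+\|m-m_*\|_{\W^{25}}+\|f_\tau-\mu\D f_*\|_{\W^{45}}+|X_\tau-\mu F|\lesssim\eta .
\end{equation}

\subsection{The case $0\le\alpha<1$}
Here $m^0=\lim_{j\to\infty}(\lambda_j-\lambda_1)>0$. We look for $\varphi=1+\mu w(X)$, independent of $I$, where $w$ has zero mean. The equation $\mu\D\varphi+\gamma\partial(m_*\varphi)=0$ reads
\[
\gamma m^0\partial w=-\gamma\mu^{-1}\partial m_*-\gamma\partial\big((m_*-m^0)w\big)-\mu\D w .
\]
Since $m_*-m^0=O(\mu)$, Lemma \ref{A-2} applies, with $\mathcal X$ and $\mathcal Y$ the functions of zero mean in $\W^{25}$ and $\W^{24}$. It gives a solution up to $O(e^{-c_0/\mu})$. By \eqref{4-3}, $r_1=\varphi_\tau+\gamma\partial(m\varphi)$ is then $O(\eta)$. The remaining term $r_2=\gamma\beta_1I^{\alpha-1}\partial(a\varphi^\alpha)$ has order $\alpha-1\le-\kappa$. This proves Lemma \ref{lem4-2} in this case.

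\subsection{The case $1\le\alpha<2$}
Now $q$ is unbounded in $\xi$, so its leading part has to be cancelled exactly, and not only up to $O(\eta)$. This is done by the normalized length element of the actual boundary,
\[
\varphi_0=|\partial z|\Big/\frac1{2\pi}\int_\T|\partial z|\,dx .
\]
It has mean $1$, and $a\varphi_0^\alpha$ is independent of $x$. Put $\varsigma=I^{1-\alpha}$ if $\alpha>1$, and $\varsigma=1/\log I$ if $\alpha=1$. For $\varphi=\varphi_0+\varsigma\chi$ we have $\partial[\varphi\,q(x,I\varphi)]=\gamma\partial\mathcal Q$, where
\[
\mathcal Q=
\begin{cases}
\beta_1a\,\varsigma^{-1}(\varphi^\alpha-\varphi_0^\alpha)+m\varphi,&\alpha>1,\\
\beta_1a\chi+\varphi\,(\beta_1a\log\varphi+m),&\alpha=1.
\end{cases}
\]
In both cases $\mathcal Q$ is a holomorphic function of $(a,m,\varphi_0,\chi,\varsigma)$ near $(1,m^0,1,0,0)$. Let $k(\varsigma)$ be the value of $\partial_\chi\mathcal Q$ at $(1,m^0,1,0,\varsigma)$. Since $k(0)=\alpha\beta_1>0$, $k$ is bounded away from zero on a complex disc $|\varsigma|<\varsigma_0$.

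We solve $\mu\D(\varphi_{0*}+\varsigma\chi)+\gamma\partial\mathcal Q_*=0$ approximately for $\chi=\mu w(X,\varsigma)$. After division by $\mu$, this equation has the form
\[
\gamma k(\varsigma)\partial w=b(X)+\mu\mathcal N(X,w)-\mu\varsigma\D w,
\]
with $b$ and $\mathcal N$ bounded and of zero mean. Let $\mathcal X$ and $\mathcal Y$ be the spaces of bounded holomorphic functions on $|\varsigma|<\varsigma_0$ with values in the functions of zero mean in $\W^{25}$ and $\W^{24}$. Lemma \ref{A-2} gives a solution up to $O(e^{-c_0/\mu})$, which is real for real $X$ and $\varsigma$.

We take $\varphi=\varphi_0+\mu\varsigma w(X,\varsigma)$, with the actual $\varphi_0$. By \eqref{4-3}, the left side of \eqref{4-8} is $O(\eta)$ in $\mathcal Y$. Since $\varsigma(I)$ is a symbol of order zero which tends to $0$, Cauchy's estimate in $\varsigma$ gives the stated bounds, with $r_2=0$. The proof of Lemma \ref{lem4-2} is complete.

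\subsection{The energy estimate}

\begin{lemma}\label{lem4-3}
Under \eqref{3-3}, $\|f(\tau)\|_{H^n}\lesssim\|f(0)\|_{H^n}+\tau$ for $\tau\le\min\{\tau_*,1/\eta\}$.
\end{lemma}

\begin{proof}
For large $\xi$, solve $\xi=I\varphi(x,I,\tau)$ in the form $I=\xi\varrho(x,\xi,\tau)$. Then $\varrho-1=O(\mu)$ and $\varrho_\tau=O(1)$ in $S^0$. Write $\{p,b\}=p_\xi b_x-p_xb_\xi$. Implicit differentiation and \eqref{4-8} give
\[
I_\tau+\{p,I\}=-I_\xi\,I\,(r_1+r_2).
\]
Extend $\varrho$ as an even function of $\xi$, and cut $\varrho-1$ off for bounded $\xi$. Dividing the last identity by $\xi$, and using that $q$ is even in $\xi$, we find
\[
\varrho_\tau+\{p,\varrho\}-q_x\varrho=O(\eta)_{S^0}+O(1)_{S^{-\kappa}} .
\]
So $b=\varrho^{2n+1}$ satisfies
\begin{equation}\label{4-4}
b_\tau+\{p,b\}-(2n+1)q_xb=O(\eta)_{S^0}+O(1)_{S^{-\kappa}} .
\end{equation}

Let $\mathsf B=\Op(b)$ and $\mathcal E=\operatorname{Re}\langle\mathsf Bg,g\rangle_{L^2}$. Since $\mathsf B=1+O(\mu)$ on $L^2$, $\mathcal E$ is comparable to $\|g\|_{L^2}^2$. The operator $\mathsf P$ is symmetric, so \eqref{4-1} yields
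\begin{align*}
\mathcal E_\tau={}&\operatorname{Re}\Big\langle\Big(\mathsf B_\tau+\ii[\mathsf P,\mathsf B]-(n+\tfrac12)\big(\mathsf B\Op(q_x)+\Op(q_x)^*\mathsf B\big)\Big)g,g\Big\rangle\\
&+\nu\operatorname{Re}\langle(\mathsf B\partial^2+\partial^2\mathsf B)g,g\rangle+O(\|g\|_{L^2}).
\end{align*}
The symbol $p$ has order at most $2-\kappa$, and $q$ has order at most $1-\kappa$. By Lemma \ref{A-3}, the operator in the first line therefore equals $\Op$ of the left side of \eqref{4-4}, up to a negligible operator. The viscous term is at most $C\nu\|g\|_{L^2}^2$, because $\mathsf B\partial^2+\partial^2\mathsf B=2\partial\mathsf B\partial+\Op(b_{xx})$ and $\operatorname{Re}\mathsf B\ge0$. Using $\|g\|_{H^{-\kappa}}\lesssim1$ and $\nu\le\eta$, we conclude that
\[
\mathcal E_\tau\le C\eta\,\mathcal E+C\mathcal E^{1/2}.
\]
Gronwall's inequality, applied to each patch, gives the claim.
\end{proof}

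\noindent{\bf Proof of Theorem \ref{thm1}:}
The maps $f_*$ and $F$ are those of Lemma \ref{lem2-3}. Put
\[
c_1=\frac{\kappa}{4n+2},\qquad c=\min\Big\{c_0,\frac{c_1}4\Big\},
\]
and take $C$ in \eqref{1-4} so large that $\delta^{c_1/4}\le\mu$. For $\nu\in(0,\delta]$, solve \eqref{3-2} from $X^0$ and a smooth datum in $H^n_\perp$ which is within $\nu$ of $f^0$. Let $\tau_*\le\delta^{-c_1/2}$ be the largest time up to which
\begin{equation}\label{4-5}
X\in\Sigma,\qquad\|\rho\|_{H^{-1/2}}\le\delta^{1/2},\qquad\|\rho\|_{H^n}\le\delta^{-c_1}.
\end{equation}
On $[0,\tau_*]$, interpolation gives
\[
\|\rho\|_{H^{n-\kappa}}\le\delta^{\frac\kappa{2n+1}-c_1}=\delta^{c_1},\qquad\|\rho\|_{H^3}\le\delta^{2/5},
\]
where the second bound uses $n\ge100$. So \eqref{3-3} holds with $\eta=\delta^{c_1}$, and $\tau_*\le1/\eta$. Lemmas \ref{lem3-2} and \ref{lem4-3} now give
\[
\|\rho\|_{H^{-1/2}}\lesssim\delta+\delta^{4/5-c_1/2},\qquad\|\rho\|_{H^n}\lesssim\delta^{-c_1/2}.
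\]
For small $\ep$ these improve the last two bounds in \eqref{4-5}. Hence either $\tau_*=\delta^{-c_1/2}$, or two centers are at distance $d/2$ at time $\tau_*$.

The bounds are uniform in $\nu$, and $f_\tau$ is bounded in $H^{n-3}$. By the Arzel\`a--Ascoli theorem, along a sequence $\nu\to0$ the times $\tau_*$ converge, $f$ converges in $C_\tau H^{n-1}$, and $X$ converges in $C^1_\tau$. The limit solves \eqref{2-2}, so it is a patch solution. It obeys the same bounds and the same alternative. In the original time, $\mu\delta^{-c_1/2}\ge\delta^{-c}$. We stop at $t=\delta^{-c}$, or earlier if two centers come to distance $d$. Finally, \eqref{1-5} follows from $\|\rho\|_{H^{n-1}}\le\delta^{c_1}$ and $|\dot X-F(X)|=\ep|\zeta|/\mu\lesssim\delta^{2/5}/\mu$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm2}:}
On the set $\{H\le H(X^0)+1,\ \mathcal I\le\mathcal I(X^0)+1\}$ the centers are bounded. So every term of $H$ is bounded below there, and hence also above. Thus this set lies in $\Sigma_{2d}$ for some $d>0$. We apply Theorem \ref{thm1} with this $d$. By \eqref{1-5}, after enlarging $C$, we have $\|f\|_{H^{n-1}}\lesssim\mu$ and $\dot X=F^0(X)+O(\ep^2)$.

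By \eqref{1-2}, the energy $\mathcal H=\frac12\int\psi\theta$ is conserved. So is $\int|\bx|^2\theta$, since $\mathcal H$ is invariant under rotations. Let $\mathsf e(f)=\frac12\iint_{D(f)^2}K(\by-\by')\,d\by\,d\by'$. Then $d\mathsf e(f)h=\int P(f)h\,dx$. Since $P(0)$ is constant and $f_i$ has zero mean, $\mathsf e(f_i)-\mathsf e(0)=O(\mu^2)$. The first moments of $D(f_i)$ are $O(\mu)$. By \eqref{2-1} and Taylor's formula, as long as $X$ stays in the set above,
\[
\mathcal H=\mathrm{const}+\pi^2H(X)+O(\ep^{-\alpha}\mu^2+\ep^2),\qquad\int|\bx|^2|\theta|=\pi\,\mathcal I(X)+O(\ep^2).
\]
Hence $H(X)$ and $\mathcal I(X)$ vary by $O(\ep^2)$. For small $\ep$, $X$ never leaves that set, and $T=\delta^{-c}$.

The curvature of $\partial D(f_i)$ is
\[
\frac{R^2+2(\partial R)^2-R\,\partial^2R}{(R^2+(\partial R)^2)^{3/2}}=1+O(\mu),
\]
so each patch is strictly convex. The patches are disjoint because $X\in\Sigma_d$ and $\ep$ is small. \qed

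\appendix
\section{Auxiliary results}

\begin{lemma}\label{A-1}
Let $\lambda_j=\int_\T K(2|\sin\frac y2|)(1-\cos jy)\,dy$. Then $\lambda_j$ is strictly increasing in $|j|\ge1$, and
\[
\lambda_j=\beta_0+\lambda(j)+O(\jb j^{\alpha-3}).
\]
Here $\lambda(\xi)$ is smooth and even. For $|\xi|\ge1$ it equals $\beta_1|\xi|^{\alpha-1}$ if $\alpha\ne1$, and $\beta_1\log|\xi|$ if $\alpha=1$. Moreover $\beta_1>0$ when $\alpha\ge1$.
\end{lemma}

\begin{proof}
For $\alpha=0$, $\lambda_j=-\pi/|j|$ when $j\ne0$. For $\alpha>0$ the integral is computed in \cite[Lemma 2.6]{CCG}; see also \cite[Lemma A.1]{CQZZ}. For $j\ge1$, up to a positive factor and an additive constant, $\lambda_j$ equals
\[
\frac{\Gamma(j+\frac\alpha2)}{(\alpha-1)\Gamma(j+1-\frac\alpha2)}\quad(\alpha\ne1),\qquad\sum_{i=1}^j\frac1{2i-1}\quad(\alpha=1).
\]
Both expressions increase with $j$. The quotient of Gamma functions is $j^{\alpha-1}(1+O(j^{-2}))$, and the sum is $\frac12\log j+\mathrm{const}+O(j^{-2})$.
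\end{proof}

The next lemma is the form of Neishtadt's argument \cite{Nei} that we use.

\begin{lemma}\label{A-2}
Let $\mathcal X,\mathcal Y$ be complex Banach spaces, $\mathcal L:\mathcal X\to\mathcal Y$ an isomorphism, and $\mathcal J:\mathcal X\to\mathcal Y$ bounded and linear. Let $b(X)\in\mathcal Y$, $\mathcal N(X,w)\in\mathcal Y$ and $G(X,w)\in\C^{2N}$ be holomorphic for $X\in\Sigma(r)$ and $\|w\|<C_0+2$, where $C_0\ge\sup\|\mathcal L^{-1}b\|$. Assume that all bounds are uniform in $\mu$. Then for small $\mu$ there is a holomorphic $w:\Sigma(r/2)\to\mathcal X$ with $\|w\|\le C_0+1$ and
\[
\big\|\mathcal Lw-b-\mu\mathcal N(X,w)-\mu\mathcal J\big(G(X,w)\cdot\nabla_Xw\big)\big\|_{\mathcal Y}\le Ce^{-c/\mu}.
\]
\end{lemma}

\begin{proof}
Let $C_1$ be a large constant, and let $\|\cdot\|_k$ be the supremum norm on $\Sigma(r-kC_1\mu)$. Put $w_0=0$ and
\[
w_{k+1}=\mathcal L^{-1}\big[b+\mu\mathcal N(X,w_k)+\mu\mathcal J(G(X,w_k)\cdot\nabla_Xw_k)\big].
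\]
Cauchy's estimate gives $\mu\|\nabla_Xw\|_{k+1}\le CC_1^{-1}\|w\|_k$. It also shows that $\mathcal N$ and $G$ are Lipschitz in $w$ on the ball of radius $C_0+1$. Choose $C_1$ large and then $\mu$ small. By induction, $\|w_k\|_k\le C_0+1$ and
\[
\|w_{k+1}-w_k\|_{k+1}\le C(\mu+C_1^{-1})\|w_k-w_{k-1}\|_k\le\tfrac12\|w_k-w_{k-1}\|_k .
\]
Take $w=w_k$ with $k+1=\lfloor r/(2C_1\mu)\rfloor$. The error is $\mathcal L(w_k-w_{k+1})=O(2^{-k})$.
\end{proof}

Finally we recall the first terms of the symbolic calculus on the circle. We write $b\in S^r$ if $|\partial_x^k\partial_\xi^lb|\le C\jb\xi^{r-l}$ for all $l$ and all $k\le20$, and we put $\Op(b)h=\sum_jb(x,j)\hat h_je^{\ii jx}$. An operator has order $r$ if it maps $H^{t+r}$ to $H^t$ for $|t|\le2$.

\begin{lemma}\label{A-3}
Let $b\in S^r$ and $b'\in S^{r'}$, with $|r|,|r'|\le2$. Then $\Op(b)$ has order $r$, $\Op(b)^*-\Op(\bar b)$ has order $r-1$, and
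\[
\Op(b)\Op(b')-\Op(bb'-\ii\,b_\xi b'_x)
\]
has order $r+r'-2$. The norms are bounded in terms of finitely many seminorms of the symbols.
\end{lemma}

\begin{proof}
The matrix of $\Op(b)$ is $\hat b(k-j,j)$, where the Fourier transform is taken in $x$. The matrix of the product is $\sum_l\hat b(k-l,l)\,\hat b'(l-j,j)$, and that of the adjoint is the complex conjugate of $\hat b(j-k,k)$. Expand the second argument of $\hat b$ around $j$ by Taylor's formula, and apply Peetre's inequality and Schur's test.
\end{proof}

\end{document}
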